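# The Shafarevich Conjecture for Complete Intersections in Irregular Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Shafarevich finiteness conjecture for smooth complete intersections of large degree, in any codimension, in an arbitrary smooth projective variety with nonzero first Betti number. The theorems of Lawrence–Sawin and Krämer–Maculan treat subvarieties of abelian varieties and rest on big monodromy statements. Here one holomorphic one-form on the ambient variety suffices, and no monodromy group is computed. We also prove the conjecture for hypersurfaces of large degree in products $B\times V$, where $B$ is abelian of dimension at least two, $V$ is arbitrary, and both factors vary in moduli.

The main new ingredient is a rigidity theorem for cohomology twisted by torsion characters. If a Kodaira–Spencer class deforms along the Picard variety, then every simple factor of the monodromy through which it acts on holomorphic forms must move with the character. Covers pulled back from the Albanese variety then supply long Frobenius cycles of noncompact simple factors, and these give the dimension inequality of the $p$-adic period method. All results are unconditional.

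## 1. Introduction

This paper studies integral points on moduli spaces of irregular varieties by means of $p$-adic period maps. We first explain the problem. The results are stated in §1.2; see Theorems 1.2, 1.4 and 1.5.

### 1.1 Motivation: Finiteness Beyond Curves

The Shafarevich conjecture predicts that canonically polarized varieties of a given type over a number field, with good reduction outside a finite set of places, are finite in number. It is a case of the Lang–Vojta conjecture; see [JL17]. Faltings proved it for curves [Fal83].

Lawrence and Venkatesh [LV20] introduced a method that applies in higher weight. It shows that integral points are not Zariski dense when a period domain is much larger than the locus of filtrations allowed by global Galois representations. That locus has two sources: the centralizer of Frobenius, and extensions that we cannot prove to be split.

Following Kantor [Kan20], Corwin and Zehavi [CZ24] enlarge the period domain by passing to the relative completion, while the Frobenius centralizer stays fixed. The price is a bound on Selmer groups, which they deduce from the Bloch–Kato conjecture. For the unipotent completion of a projective curve over $\mathbb Q$, Zehavi has since proved the corresponding inequality unconditionally [Zeh26].

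On a curve, non-density is finiteness. On a moduli space one needs the dimension inequality on *every subvariety*, and the monodromy of an arbitrary subvariety is rarely known. Lawrence and Sawin [LS20] overcame this for hypersurfaces in abelian varieties. They twist cohomology by torsion characters and prove big monodromy by sheaf convolution. The monodromy theorem of [JKLM22] extends this to higher codimension, and Krämer and Maculan deduce finiteness for large classes of varieties with ample normal bundle in their Albanese variety, or with globally generated cotangent bundle [KM23, KM25]. In all of these results the Albanese map is finite.

We allow the Albanese map to have fibres of any dimension.

### 1.2 Main Results

**Convention 1.1.** Fix a number field $K\subset\mathbb C$, a finite set $S$ of finite places, an integer $N$ and a Hilbert polynomial. Let $\mathscr H$ be the set of smooth closed subschemes of $\mathbb P^N_{\mathcal O_{K,S}}$ with this Hilbert polynomial.

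Let $M$ be a smooth connected projective variety with a very ample line bundle $\mathcal O(1)$. A *complete intersection of type* $(d_1,\dots,d_c)$ in $M$ is a smooth intersection $D_1\cap\dots\cap D_c$ of codimension $c$, where $\mathcal O(D_i)$ is algebraically equivalent to $\mathcal O(d_i)$.

**Theorem 1.2 (Irregular ambient varieties; §5.2).** *Let $M/\overline K$ satisfy $H^0(M,\Omega^1_M)\ne0$. There is an integer $d_0$, depending only on $(M,\mathcal O(1))$, with the following property. Let $1\le c\le\dim M-2$ and $d_1,\dots,d_c\ge d_0$. Among the geometric generic fibres of members of $\mathscr H$, only finitely many isomorphism classes are complete intersections of type $(d_1,\dots,d_c)$ in $M$.*

Complete intersections of dimension one are covered by Faltings' theorem.

**Corollary 1.3.** *Suppose moreover that $M$ has a smooth projective model $\mathcal M$ over $\mathcal O_{K,S}$. The complete intersections of this type that are defined over $K$ and have smooth closure in $\mathcal M$ lie in finitely many orbits of $\operatorname{Aut}^0(M)(\overline K)$. If $H^0(M,T_M)=0$, they are finite in number.*

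For example, one may take $M=C\times V$, with $C$ a curve of positive genus and $V$ arbitrary. For $V=\mathbb P^r$ and $c=1$, the theorem concerns families of projective hypersurfaces over $C$ with smooth total space.

For products we can also let the ambient variety move. The next statement imposes no condition on the reduction of $V$.

**Theorem 1.4 (Moving ambient varieties; §5.2).** *Fix $r$ and $\delta$. Consider all products $B\times V$ over $\overline K$, with the Segre polarization, where $B,V\subset\mathbb P^r$ are smooth and connected of degree at most $\delta$, the variety $B$ is abelian of dimension at least $2$, and $\dim V\ge1$. There is $d_0(r,\delta)$ such that, for each $d\ge d_0$, only finitely many isomorphism classes of smooth hypersurfaces of type $d$ in these products occur as geometric generic fibres of members of $\mathscr H$.*

Both theorems come from a non-density statement whose hypotheses involve one tangent vector at one point. Call a class in $H^1(X,T_X)$ *mobile* if it is a sum of classes that deform to $H^1(X,T_X\otimes P)$ as $P$ leaves the origin along a curve in $\operatorname{Pic}^0(X)$; see Definition 2.1.

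**Theorem 1.5 (Non-density; Theorem 5.1 and Proposition 2.3).** *Let $Y/K$ be smooth, quasi-projective and geometrically connected, and let $Z\to Y$ be a smooth projective family of connected irregular varieties of dimension $n$. Suppose that some tangent vector at some $y\in Y(\mathbb C)$ has Kodaira–Spencer class $\xi$ satisfying:*

1. *$\xi$ is mobile;*
2. *for general $P\in\operatorname{Pic}^0(Z_y)$, the map $\xi\colon H^0(Z_y,\Omega^n\otimes P)\to H^1(Z_y,\Omega^{n-1}\otimes P)$ is nonzero.*

*Then the $S$-integral points of a finite-type model of $Y$ are never Zariski dense.*

The non-density theorem of [KM23] assumes instead that the twisted monodromy contains a product of full classical groups, together with an inequality between Hodge numbers.

### 1.3 The Method and Its Limits

We enlarge the period domain through the reductive quotient, using the tower of covers pulled back from the Albanese variety. The dimension inequality needs only many distinct noncompact simple factors, permuted by Frobenius in long cycles. Their type is irrelevant.

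The difficulty is that a single factor could be shared by all characters. We show that such a factor would split the action of $\xi$ algebraically over the Picard variety. Deforming $\xi$ then produces a summand of the Fourier–Mukai transform of $\omega_X$ whose determinant is invariant under an infinite group of translations. This is impossible.

The use of torsion characters, Galois homotheties and induction on subvarieties is due to [LS20]. The treatment of non-semisimple representations by purity and relative position of flags follows [LV20, §§10–11] and [LS20]. The link between flat endomorphisms and non-rigid families is classical; see [Pet90]. Our Torelli lemma uses the Koszul method of [LWP77, Gre85].

The results are ineffective, and they do not reach regular ambient varieties such as $\mathbb P^r$. Some hypothesis like mobility is to be expected. For a constant curve $C$ of genus at least $2$, a family $C\times X_y$ satisfies (2) whenever $X_y$ is regular and satisfies infinitesimal Torelli for top forms. Removing (1) would therefore also settle the conjecture for hypersurfaces of general type in $\mathbb P^r$.

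### 1.4 Plan of Paper

- §2 studies Kodaira–Spencer classes on a single irregular variety.
- §3 proves the rigidity theorem and counts noncompact monodromy factors.
- §4 proves a dimension criterion for non-density.
- §5 deduces the main results.

## 2. Kodaira–Spencer Classes and the Picard Variety

This section contains the geometric input.

- §2.1 defines null classes and proves that mobile classes are null.
- §2.2 proves a twisted infinitesimal Torelli theorem.
- §2.3 verifies nullity in the situations of Theorems 1.2 and 1.4.

### 2.1 Mobile Classes and Null Classes

Let $X$ be a smooth connected complex projective variety of dimension $n$. Let $\alpha\colon X\to A$ be a morphism to a nonzero abelian variety that induces an isogeny from the Albanese variety. We write the group $\widehat A=\operatorname{Pic}^0(A)$ additively and regard its points as line bundles on $X$. Let $\mathcal P$ be the pullback of the Poincaré bundle to $X\times\widehat A$. Set
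$$E^p(P)=H^{n-p}(X,\Omega^p_X\otimes P),\qquad \mathcal E=\operatorname{pr}_{2*}(\omega_X\otimes\mathcal P).$$
The $E^p$ are vector bundles on a dense Zariski open subset of $\widehat A$, where $E^n=\mathcal E$. A Kähler metric on $X$ and the flat unitary metrics on the bundles $P$ give them $L^2$ norms, through harmonic representatives. A class in $H^1(X,T_X\otimes P')$ acts by cup product from $E^n(P)$ to $E^{n-1}(P+P')$.

**Definition 2.1.**

1. A class in $H^1(X,T_X)$ is *mobile* if it is a sum of classes $\eta_0$ of the following kind. There are a smooth pointed curve $(C,0)$, a nonconstant family $(P_c)_{c\in C}$ in $\operatorname{Pic}^0(X)$ with $P_0$ trivial, and a class on $X\times C$ whose restrictions are $\eta_c\in H^1(X,T_X\otimes P_c)$.
2. A *bounded operator* is an algebraic homomorphism $\psi\colon E^{n-1}\to E^n$, defined on a dense Zariski open subset of $\widehat A$, whose norm is bounded on a subset that is dense in the analytic topology.
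3. A class $\xi\in H^1(X,T_X)$ is *null* if $\operatorname{tr}(\psi\xi\mid E^n)=0$ for every $\alpha$ and every bounded operator $\psi$.

**Lemma 2.2.** *For $\psi$ bounded and $\eta\in H^1(X,T_X\otimes P')$, the composite $\psi\eta$ extends to a homomorphism $\mathcal E\to t_{P'}^*\mathcal E$ on all of $\widehat A$.*

*Proof.* Locally, $\mathcal E$ is the kernel of the first differential in a complex of vector bundles computing the cohomology of $\omega_X\otimes P$. Hence it is reflexive. Outside codimension two it is a subbundle of the first term, so its fibres inject into $H^0(X,\omega_X\otimes P)$. There the $L^2$ norm is a continuous metric on $\mathcal E$.

Harmonic projection does not increase norms. The norm of $\eta$ on $E^n(P)$ is therefore bounded independently of $P$, in terms of the supremum of a Dolbeault representative. Thus $\psi\eta$ is bounded on a dense set, and by continuity wherever it is defined. It has no pole along any divisor, and reflexivity gives the extension. ∎

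**Proposition 2.3.** *Mobile classes are null.*

*Proof.* By linearity it suffices to treat a class $\eta_0$ as in Definition 2.1(1). After a base change, the curve $C$ lifts to $\widehat A$.

Suppose that $\operatorname{tr}(\psi\eta_0)\neq0$. By Lemma 2.2, $\psi\eta_0$ is an endomorphism of $\mathcal E$. Its characteristic polynomial has constant coefficients and a nonzero root. The corresponding generalized eigensheaf is a direct summand $\mathcal F\subseteq\mathcal E$, of rank $s\ge1$. Put $\mathcal L=\det\mathcal F$.

The maps $\psi\eta_c$ induce homomorphisms
$$\mathcal F\longrightarrow t_{P_c}^*\mathcal F.$$
At a general point of $\widehat A$ these depend algebraically on $c$, and the one with $c=0$ is invertible. So for $c$ near $0$ we obtain a nonzero map $\mathcal L\to t_{P_c}^*\mathcal L$. The two bundles are algebraically equivalent, so they are isomorphic. The stabilizer of $\mathcal L$ is therefore infinite. It contains a nonzero abelian subvariety $A'\subseteq\widehat A$, and $\mathcal L$ is algebraically trivial on every coset of $A'$.

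Fix a general $P$, so that $\mathcal F_P$ is an $s$-dimensional space of sections of $\omega_X\otimes P$. For $(x_1,\dots,x_s)$ in a dense open subset of $X^s$, evaluation at the $x_i$ is injective on $\mathcal F_P$. Its determinant is a homomorphism
$$\mathcal L\longrightarrow\mathcal P_{x_1}\otimes\dots\otimes\mathcal P_{x_s}$$
that does not vanish at $P$. Both bundles are algebraically trivial on $P+A'$, so they are isomorphic there. The image of $\sum\alpha(x_i)$ in the dual of $A'$ is therefore constant. This contradicts the fact that $\alpha(X)$ generates $A$. ∎

### 2.2 Twisted Infinitesimal Torelli

In the rest of this section, $X\subset M$ is a complete intersection of type $(d_1,\dots,d_c)$, with $c\ge1$ and $n=\dim X\ge2$. Put $L_i=\mathcal O(D_i)$. By the Lefschetz theorem, $\operatorname{Pic}^0(X)=\operatorname{Pic}^0(M)$. We assume that the $d_i$ are large; in particular $\omega_X$ is ample.

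All lower bounds on the $d_i$ come from Serre vanishing and Castelnuovo–Mumford regularity. They are uniform in twists by $\operatorname{Pic}^0(M)$, and uniform as $(M,\mathcal O(1))$ ranges over a bounded family.

**Lemma 2.4.** *For every $P\in\operatorname{Pic}^0(M)$ and every nonzero $\xi\in H^1(X,T_X)$, the map $\xi\colon E^n(P)\to E^{n-1}(P)$ is nonzero. Moreover, $H^0(X,T_M|_X)=H^0(M,T_M)$.*

*Proof.* **Restriction.** Let $\mathcal G$ range over a bounded family of vector bundles on $M$, and let $L$ be a nonempty product of the $L_i$. Then $H^q(M,\mathcal G\otimes L^{-1})=0$ for $q<\dim M$. The Koszul resolution of $\mathcal O_X$ gives
$$H^0(X,\mathcal G|_X)=H^0(M,\mathcal G),\qquad H^q(X,\mathcal G\otimes L^{-1}|_X)=0\quad(q<n).$$
This proves the last assertion. The bundle $\Omega_X^{n-1}$ is resolved by the bundles $\operatorname{Sym}^k(\bigoplus L_i^{-1})\otimes\Omega_M^{n-1-k}|_X$, for $0\le k\le n-1$. Hence
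$$H^0(X,\Omega_X^{n-1}\otimes P(t))=H^0(M,\Omega_M^{n-1}\otimes P(t))\qquad(-1\le t\le2).\tag{2.1}$$

**One multiplication.** Let $\mathcal B$ be a line bundle generated by a space of sections $W$, and let $\mathcal G$ be a vector bundle. By the exact Koszul complex of $W$, the kernel of
$$H^1(\mathcal G)\to W^\vee\otimes H^1(\mathcal G\otimes\mathcal B)$$
is the middle cohomology of
$$W^\vee\otimes H^0(\mathcal G\otimes\mathcal B)\to\Lambda^2W^\vee\otimes H^0(\mathcal G\otimes\mathcal B^2)\to\Lambda^3W^\vee\otimes H^0(\mathcal G\otimes\mathcal B^3).\tag{2.2}$$

**Iteration.** Choose $e_0$ such that all twists of $\omega_M(e_0)$ by $\operatorname{Pic}^0(M)$ are globally generated. Put $e=\sum d_i-e_0$. Then $\mathcal B=\omega_X\otimes P(-e)$ is globally generated, and $\mathcal B(-e)$ is anti-ample.

First take $\mathcal G=T_X=\Omega_X^{n-1}\otimes\omega_X^{-1}$. The middle term of (2.2) vanishes by Nakano's theorem. So some multiple of $\xi$ is nonzero in $H^1(X,\Omega_X^{n-1}\otimes P(-e))$.

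Next take $W=H^0(M,\mathcal O(1))$ and $\mathcal G=\Omega_X^{n-1}\otimes P(-j)$, for $j=e,e-1,\dots,1$. If $j\ge3$, the middle term of (2.2) again vanishes. If $j\le2$, then (2.1) identifies (2.2) with the same complex on $M$. Its middle cohomology embeds in $H^1(M,\Omega_M^{n-1}\otimes P(-j))$, which is zero by Nakano's theorem since $n<\dim M$.

Every step is therefore injective. Some product of the sections used is a section of $\omega_X\otimes P$ whose product with $\xi$ is nonzero. ∎

### 2.3 Two Sources of Null Classes

**Proposition 2.5.** *Assume that $M$ is irregular.*

1. *The Kodaira–Spencer class of any first-order deformation of the divisors $D_1,\dots,D_c$ inside $M$ is mobile.*
2. *If $c=1$ and $M=B\times V$ is as in Theorem 1.4, then every class in $H^1(X,T_X)$ is null.*

*Proof.* (1) The class is a sum of classes coming from sections $s\in H^0(D_i,L_i)$, by restriction to $X$ and the connecting map of the normal sequence. It suffices to deform each such $s$ to a section of $L_i\otimes P_c$ on $D_i$.

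We have $H^1(M,L_i\otimes P)=0$ for all $P$. So the divisors algebraically equivalent to $D_i$ form a projective bundle over $\operatorname{Pic}^0(M)$. If $s$ is tangent to the fibre, it comes from $H^0(M,L_i)$, and it deforms along any curve.

Otherwise, choose a curve of divisors $\{f_c=0\}$ tangent to $s$, with $f_c\in H^0(M,L_i\otimes P_c)$ and local parameter $c$. The family $P_c$ is nonconstant. Since $f_0$ vanishes on $D_i$, the sections $c^{-1}f_c|_{D_i}$ form the required deformation of $s$.

(2) Write $L=L_B\boxtimes L_V$ for $\mathcal O(X)$. If $P|_B$ is nontrivial, the Künneth formula shows that $\Omega_M^p\otimes P$ has no cohomology, for every $p$. This holds outside a subset of $\widehat A$ of codimension $\dim B\ge2$. For such $P$,
$$E^n(P)=H^0(M,\omega_M\otimes L\otimes P).$$
Hence $\mathcal E$ is the pullback to $\widehat A$ of the exterior product of the transforms of $L_B$ and $\omega_V\otimes L_V$. After an isogeny, the transform of $L_B$ is a direct sum of copies of one anti-ample line bundle [Muk81, Proposition 3.11]. A general translate of that line bundle admits no nonzero map from it. Thus
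$$\operatorname{Hom}(\mathcal E,t_{P'}^*\mathcal E)=0\qquad\text{for general }P'.$$
Fix such a $P'$. By Lemma 2.2, a bounded operator $\psi$ kills the products of $E^n(P-P')$ with the classes in $H^1(X,T_X\otimes P')$ that come from $H^0(M,L\otimes P')$.

For general $P$ these products span $E^{n-1}(P)$. Indeed, each of the maps
$$\begin{aligned}H^0(M,L\otimes P')\otimes H^0(M,\omega_M\otimes L\otimes(P-P'))&\to H^0(M,\omega_M\otimes L^2\otimes P)\\&\to H^0(X,\omega_X\otimes L\otimes P)\to E^{n-1}(P)\end{aligned}$$
is onto. The first is onto by regularity, and the second by Kodaira vanishing. The cokernel of the third embeds in $H^1(X,\Omega^n_M\otimes L\otimes P|_X)$. This group is zero because $H^1(M,\Omega_M^n\otimes L\otimes P)=H^2(M,\Omega_M^n\otimes P)=0$. Hence $\psi=0$. ∎

## 3. Monodromy in the Albanese Tower

This section turns a null class into a large supply of monodromy factors.

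- §3.1 divides the simple factors into fixed and moving ones.
- §3.2 shows that a null class cannot act on holomorphic forms through a fixed factor.
- §3.3 counts the moving factors.

Let $f\colon Z\to Y$ be a smooth projective family over a smooth connected complex quasi-projective variety. Let $\alpha\colon Z\to A$ be a morphism whose restriction to $X=Z_y$ is as in §2.1. Put $g=\dim A$ and $\Gamma=\pi_1(Y,y)$. Let $\xi$ be the Kodaira–Spencer class of a tangent vector at $y$.

For $\chi$ in the torus $\mathbb T=\operatorname{Hom}(\pi_1(A),\mathbb C^\times)$, set $\mathbb W_\chi=R^nf_*\alpha^*\mathbb C_\chi$, with fibre $W_\chi$ at $y$. Let $f_m\colon Z_m\to Y$ be the family obtained by pulling back multiplication by $m$ on $A$. Then
$$R^nf_{m*}\mathbb C=\bigoplus_{\chi\in\mathbb T[m]}\mathbb W_\chi .$$
A torsion character $\chi$ corresponds to a torsion point $P_\chi\in\widehat A$, and the Hodge decomposition of $W_\chi$ is $\bigoplus_pE^p(P_\chi)$. We take the Kähler class to be the restriction of a relatively ample class. The $L^2$ metric is then the Hodge metric of a flat polarization.

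**Fact 3.1** ([Del71, §4], [Del87, 1.13], [And92]). *Let $\chi$ be torsion.*

1. *The local system $\mathbb W_\chi$ is semisimple. The Lie algebra $\mathfrak g_\chi$ of its algebraic monodromy group is semisimple.*
2. *The algebra $\mathfrak g_\chi$ is graded by the Hodge decomposition and stable under the Hermitian adjoint, and so is each simple ideal. The action of $\xi$ on $W_\chi$ is an element of $\mathfrak g_\chi$ of degree $-1$.*
3. *An irreducible local system underlies at most one polarizable complex variation of Hodge structure, up to shift.*
4. *For a smooth projective family, the monodromy invariants in the cohomology of a fibre are the image of the cohomology of any smooth compactification of the total space.*

A simple ideal is *noncompact* if its Hodge grading is nontrivial.

### 3.1 Fixed and Moving Factors

On a dense open subset $\mathbb T^\circ\subseteq\mathbb T$, the $W_\chi$ form an algebraic vector bundle with an action of $\Gamma$. Let $G$ be the Zariski closure of $\Gamma$ in the geometric generic fibre. **We assume that $G$ is connected.** This can be arranged by a finite étale cover of $Y$.

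Write the adjoint semisimple quotient of $G$ as a product $\prod_kH_k$ of simple groups. After shrinking $\mathbb T^\circ$, this quotient spreads out over a connected finite étale cover $\mathbb T'\to\mathbb T^\circ$. We obtain algebraic families of homomorphisms
$$\rho_{k,t}\colon\Gamma\to H_k(\mathbb C),\qquad t\in\mathbb T'.$$
Let $\mathfrak h_{k,t}$ be the adjoint local system of $\rho_{k,t}$.

After shrinking again, $(\rho_{k,t})_k$ has Zariski dense image for every $t$. To see this, note that a subgroup of $\prod H_k$ is dense if and only if it spans $\prod\operatorname{End}(\operatorname{Lie}H_k)$ and has infinite image in each $H_k$. The first condition is open. By Jordan's theorem, the second is witnessed by the noncommutation of suitable fixed powers of two elements, which is also open.

Suppose that $t$ lies over a torsion character $\chi$. The monodromy group of $\mathbb W_\chi$ maps onto $\prod H_k$ with solvable kernel. By Fact 3.1(1),
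$$\mathfrak g_\chi\simeq\bigoplus_k\mathfrak h_{k,t}.\tag{3.1}$$
The summands are irreducible and pairwise non-isomorphic as $\Gamma$-modules. Write $\xi_{k,t}$ for the components of $\xi$.

**Definition 3.2.** The index $k$ is *fixed* if the function $t\mapsto\operatorname{tr}\operatorname{Ad}\rho_{k,t}(\gamma)$ is constant for every $\gamma\in\Gamma$. Otherwise it is *moving*.

**Lemma 3.3.** *There is an integer $b_0\ge2$ with the following property. If $k$ is moving and $b\ge b_0$, then for $t$ outside a proper closed subset of $\mathbb T'$, lying over $\chi$, the local system $\mathfrak h_{k,t}$ is not isomorphic to any $\mathfrak h_{l,t'}$ with $t'$ over $\chi^b$.*

*Proof.* Choose $\gamma$ whose trace on $\mathfrak h_{k,t}$ is nonconstant. For each $l$, the pairs $(\chi,\operatorname{tr}\operatorname{Ad}\rho_{l,t}(\gamma))$ are dense in an irreducible hypersurface $\Delta_l\subset\mathbb T\times\mathbb A^1$. Use coordinates $(z_1,\dots,z_{2g},w)$. Let $\deg_w\Delta_l>0$ and $\deg_j\Delta_l\ge0$ be the degrees of the projections that forget $w$ and $z_j$, respectively.

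If the assertion fails for $b$, then $(z,w)\mapsto(z^b,w)$ maps $\Delta_k$ onto some $\Delta_l$, with some degree $e$. Hence
$$b^{2g}\deg_w\Delta_k=e\deg_w\Delta_l,\qquad b^{2g-1}\deg_j\Delta_k=e\deg_j\Delta_l.$$
Since the trace is nonconstant, $\deg_j\Delta_k>0$ for some $j$. The two equations then determine $b$ in terms of $k$ and $l$. So only finitely many $b$ can fail. ∎

### 3.2 Rigidity

**Theorem 3.4 (Rigidity).** *Let $\xi$ be null and let $k$ be fixed. There is a dense Zariski open subset $U\subseteq\widehat A$ such that $\xi_{k,t}$ vanishes on $E^n(P_\chi)$ whenever $t$ lies over a torsion character $\chi$ with $P_\chi\in U$.*

*Proof.* We will show that the Hermitian adjoints of the $\xi_{k,t}$ come from a bounded operator.

**Step 1: the fixed factor.** The irreducible local systems $\mathfrak h_{k,t}$ all have the same character, so they are isomorphic. An isomorphism between two of them conjugates the Zariski closures of $\Gamma$, and so induces an isomorphism of local systems of Lie algebras. Call the common local system of Lie algebras $\mathfrak h$. For torsion $\chi\in\mathbb T^\circ$, (3.1) gives an embedding
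$$\iota_\chi\colon\mathfrak h\to\operatorname{End}\mathbb W_\chi .$$

By Fact 3.1(3), the Hodge structure induced on $\mathfrak h$ does not depend on $\chi$; the bracket fixes the shift. Its Higgs field is $\operatorname{ad}\theta$ for an element $\theta\in\mathfrak h_y$ of degree $-1$, and $\xi_{k,t}=\iota_\chi(\theta)$. We may assume $\theta\ne0$.

The involution $*$ induced on $\mathfrak h_y$ by the Hermitian adjoint is also independent of $\chi$. Indeed, up to sign and the Weil operator, it is an antilinear automorphism commuting with $\Gamma$. Such an automorphism is unique, because $\Gamma$ is dense in the adjoint group.

Now $\operatorname{tr}\bigl(\iota_\chi(\theta)\iota_\chi(\theta^*)\bigr)$ is a multiple of the Killing form evaluated on $(\theta,\theta^*)$. The multiplier depends only on the isomorphism class of $W_\chi$ as an $\mathfrak h_y$-module. These modules have bounded dimension, so finitely many classes occur. Thus the norm of $\iota_\chi(\theta^*)$ is bounded independently of $\chi$.

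**Step 2: the isotypic part is algebraic.** Fix one torsion character in $\mathbb T^\circ$, of order $m_0$. By Poincaré duality, $\mathfrak h$ is a direct summand, up to shift, of the degree $2n$ cohomology of $Z'=Z_{m_0}\times_YZ_{m_0}$ over $Y$.

Let $\overline V$ be a smooth projective compactification of $Z'\times_YZ\times_YZ$. The map $(z',z_1,z_2)\mapsto\alpha(z_1)-\alpha(z_2)$ extends to a morphism $\beta\colon\overline V\to A$. Restrict to the fibre at $y$ and project to a Künneth component. Using Serre duality and the Killing form, we obtain maps
$$\bigoplus_{p+q=4n}H^q(\overline V,\Omega^p\otimes\beta^*P)\longrightarrow\operatorname{Hom}\bigl(\mathfrak h_y,\operatorname{End}E(P)\bigr),\qquad E=\bigoplus_pE^p.$$
On a dense Zariski open subset $U\subseteq\widehat A$, they form a homomorphism of algebraic vector bundles of constant rank. Let $\mathcal H$ be its image.

Apply Fact 3.1(4) to a finite étale cover of $\overline V$. At a torsion point $P_\chi\in U$, it identifies the fibre of $\mathcal H$ with $\operatorname{Hom}_\Gamma(\mathfrak h_y,\operatorname{End}W_\chi)$, through the Hodge decompositions. At these points, evaluation
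$$\mathcal H\otimes\mathfrak h_y\to\operatorname{End}E$$
is injective, and its image is the $\mathfrak h$-isotypic part. The trace form is nondegenerate on this image because $\mathfrak h$ is self-dual. Torsion points are Zariski dense, so after shrinking $U$ both properties hold everywhere on $U$. Orthogonal projection for the trace form is then an algebraic homomorphism
$$\operatorname{End}E\to\mathcal H\otimes\mathfrak h_y.$$

**Step 3: the bounded operator.** Cup product with $\xi$ is an algebraic section of $\operatorname{End}E$. At $P_\chi$, for torsion $\chi\in\mathbb T^\circ$, its projection is $\iota_\chi\otimes\theta$, since the other summands in (3.1) are not isomorphic to $\mathfrak h$. Contract with a linear form on $\mathfrak h_y$ taking the value $1$ at $\theta$. This gives an algebraic section $\iota$ of $\mathcal H$ that specializes to the $\iota_\chi$.

Let $\psi\colon E^{n-1}\to E^n$ be the restriction of $\iota(\theta^*)$. The points $P_\chi$ in question are dense in the analytic topology. By Step 1, $\psi$ is a bounded operator.

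At such a point, $\iota(\theta^*)=\xi_{k,t}^*$ raises the Hodge degree, so it kills $E^n$. It also commutes with $\xi-\xi_{k,t}$, which lies in the other simple ideals. Therefore $\psi\xi=\xi_{k,t}^*\xi_{k,t}$ on $E^n$, and
$$0=\operatorname{tr}(\psi\xi\mid E^n)=\bigl\|\xi_{k,t}|_{E^n}\bigr\|^2.\qquad∎$$

### 3.3 Counting Noncompact Factors

Let $\mathfrak g^{(m)}=\bigoplus_{i\in I_m}\mathfrak g_i$ be the decomposition of the monodromy Lie algebra of $R^nf_{m*}\mathbb C$ into simple ideals. Set
$$\Xi_i=\{\chi\in\mathbb T[m]:\mathfrak g_i\text{ acts nontrivially on }W_\chi\}.$$
The simple ideals of $\mathfrak g_\chi$ are the $\mathfrak g_i$ with $\chi\in\Xi_i$. Let $h$ be an upper bound for $(\dim W_\chi)^2$ over all $\chi$. Then
$$\dim\mathfrak g_i\le h,\qquad\sum_{i\in I_m}|\Xi_i|\le h\,m^{2g}.\tag{3.2}$$

**Corollary 3.5.** *Suppose that $\xi$ is null and acts nontrivially on $E^n(P)$ for general $P$. Fix finitely many integers $b_1,\dots,b_R\ge b_0$. For all large $m$, at least half of the characters $\chi\in\mathbb T[m]$ have the following property: there is $i\in I_m$ such that $\mathfrak g_i$ is noncompact, $\chi\in\Xi_i$, and $\chi^{b_j}\notin\Xi_i$ for every $j$.*

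*Proof.* A proper Zariski closed subset of $\mathbb T$ or of $\widehat A$ meets the compact group of unitary characters in a closed set of measure zero. It therefore contains $o(m^{2g})$ of the $m$-torsion points. We may discard finitely many such sets.

So we may assume that $\chi$ and all $\chi^{b_j}$ lie in $\mathbb T^\circ$, that $\xi$ is nonzero on $E^n(P_\chi)$, and that Lemma 3.3 and Theorem 3.4 apply at $\chi$. Some component $\xi_{k,t}$ is nonzero on $E^n(P_\chi)$. Then $\mathfrak h_{k,t}$ is noncompact, and $k$ is moving by Theorem 3.4.

Let $\mathfrak g_i$ be the corresponding ideal. If $\chi^{b_j}\in\Xi_i$, then $\mathfrak h_{k,t}$ is also a summand of (3.1) for $\chi^{b_j}$. This contradicts Lemma 3.3. ∎

## 4. The Dimension Criterion

This section adapts the method of [LV20] to a family with many simple monodromy factors of bounded dimension.

- §4.1 sets up the realizations and the period maps.
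- §4.2 shows that long Frobenius cycles of noncompact factors exclude Zariski density.

### 4.1 Realizations and Period Maps

Let $Y/K$ be smooth, quasi-projective and geometrically connected, of positive dimension. Let $Z\to Y$ be smooth and projective of relative dimension $n$; its fibres may be disconnected. Assume that the algebraic monodromy group of its middle cohomology is connected. Spread the family out over a smooth model $\mathcal Y/\mathcal O_{K,S}$.

Let $\Sigma\subseteq\mathcal Y(\mathcal O_{K,S})$ be Zariski dense. We will repeatedly replace $\Sigma$ by a Zariski dense member of a finite partition. Let $p$ be a sufficiently large prime that splits completely in $K$. We use $\overline{\mathbb Q}_p$-coefficients throughout.

For $x\in\Sigma$, let $\mathfrak g_x\subseteq\operatorname{End}H^n_{\text{ét}}(Z_{x,\overline K},\overline{\mathbb Q}_p)$ be the geometric monodromy Lie algebra. It is stable under $G_K$. Since the monodromy group is connected, its simple ideals $\mathfrak g_{x,i}$ are indexed by a $G_K$-set $I$ that does not depend on $x$.

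The algebra $\mathfrak g_x$ is the annihilator of the monodromy-invariant tensors. By Fact 3.1(4) and duality, these are Künneth components of classes restricted from compactified fibre powers of $Z$. The same description defines a horizontal bundle of Lie algebras in de Rham cohomology. Under any complex embedding it becomes the Betti monodromy algebra. By functoriality of the $p$-adic comparison theorem, its fibre at $x$ is $D_{\mathrm{cris}}(\mathfrak g_x)$ at every place $v\mid p$.

We may assume that $\Sigma$ lies in one residue disk for each $v\mid p$. The Gauss–Manin connection then identifies all the $D_{\mathrm{cris}}(\mathfrak g_x)$ at $v$ with one Lie algebra $\mathfrak g_v$, compatibly with crystalline Frobenius $\varphi$; see [LV20, §3].

The comparison isomorphism matches the simple ideals of $\mathfrak g_x$ with those of $\mathfrak g_v$. After shrinking $\Sigma$, the matching is independent of $x$, and we write $\mathfrak g_v=\bigoplus_{i\in I}\mathfrak g_{v,i}$. The permutation representation on $I$ is crystalline with finite image, hence unramified at $v$. The map $\varphi$ permutes the $\mathfrak g_{v,i}$ with the same cycles as $\operatorname{Frob}_v$.

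Let $\check D_{v,i}$ be the orbit of the Hodge filtration of $\mathfrak g_{v,i}$ under the adjoint group. Say that $i$ is *noncompact at $v$* if this filtration is nontrivial, that is, if $\dim\check D_{v,i}\ge1$. The Hodge filtrations define a $p$-adic analytic period map $\Phi_v$ from the residue disk to $\prod_i\check D_{v,i}$.

**Fact 4.1** (Bakker–Tsimerman [BT19, Theorem 1.1]). *Consider a polarized integral variation of Hodge structure on a smooth complex variety $Y$. Let $\Phi$ be a local period map, with values in the orbit $\check D$ of the connected algebraic monodromy group. If $\mathscr Z\subset\check D$ is closed of codimension at least $\dim Y$, then every positive-dimensional component of $\Phi^{-1}(\mathscr Z)$ lies in a proper algebraic subvariety of $Y$.*

**Lemma 4.2** (cf. [LV20, Lemma 9.3]). *The Zariski closure of $\Phi_v(\Sigma)$ has codimension less than $\dim Y$ in $\prod_i\check D_{v,i}$. The same holds after projecting to any subproduct.*

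*Proof.* Suppose that $\Phi_v(\Sigma)\subseteq\mathscr Z$, with $\mathscr Z$ closed of codimension at least $\dim Y$. The map $\Phi_v$ converges on a closed polydisk containing $\Sigma$, and there $\Phi_v^{-1}(\mathscr Z)$ has finitely many irreducible components. One of them, $C$, contains a Zariski dense subset of $\Sigma$. In particular $\dim C\ge1$.

Choose $x\in C\cap\Sigma$. The formal period map based at $x$ is defined over $K$. An isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$ therefore identifies the formal germ of $\Phi_v^{-1}(\mathscr Z)$ at $x$ with that of a complex analytic set as in Fact 4.1. So a nonzero algebraic function vanishes on this germ, and hence on $C$. This is a contradiction. For a subproduct, take the inverse image of $\mathscr Z$. ∎

**Fact 4.3** (Faltings [Fal83]; cf. [LV20, Lemma 2.3]). *Fix a number field, a finite set of its places, a finite extension of $\mathbb Q_p$ and a dimension. There is a finite set of further places whose Frobenius traces determine, up to isomorphism, every semisimple Galois representation of this dimension, with these coefficients, that is unramified outside the given set.*

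### 4.2 Long Frobenius Cycles

**Theorem 4.4.** *Let $\epsilon>0$, let $h\ge1$, and put*
$$\epsilon'=\frac{\epsilon}{[K:\mathbb Q](nh+1)}.$$
*Let $R$ be an integer with $R\epsilon'\ge h^2+\dim Y$. In the setting of §4.1, there is no $G_K$-orbit $J\subseteq I$ with all of the following properties:*

1. *the ideals indexed by $J$ have dimension at most $h$;*
2. *for every $v\mid p$, all cycles of $\operatorname{Frob}_v$ on $J$ have length at least $R$;*
3. *for some $v_0\mid p$, at least $\epsilon|J|$ elements of $J$ are noncompact at $v_0$.*

*Proof.* Suppose that $J$ exists. Then $|J|\ge R$, and each $\operatorname{Frob}_v$ has at most $|J|/R$ cycles on $J$. After shrinking $\Sigma$, we will find a place $v$ such that the period image of $\Sigma$ in $\prod_{j\in J}\check D_{v,j}$ has codimension at least
$$\epsilon'|J|-h^2|J|/R\ \ge\ R\epsilon'-h^2\ \ge\ \dim Y.\tag{4.1}$$
This contradicts Lemma 4.2.

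Fix $j_0\in J$, with stabilizer $G_L\subseteq G_K$. The representation $\mathfrak g_{x,J}=\bigoplus_{j\in J}\mathfrak g_{x,j}$ is induced from the $G_L$-representation $\mathfrak g_{x,j_0}$. We may assume that the latter is semisimple for all $x\in\Sigma$, or for none.

**The semisimple case.** The representations $\mathfrak g_{x,j_0}$ are defined over a fixed finite extension of $\mathbb Q_p$ and are unramified outside $S$ and $p$. At any other place, the Frobenius trace depends only on the reduction of $x$. By Fact 4.3, we may assume that they are all isomorphic.

By induction from $G_L$ to $G_K$, the $\mathfrak g_{x,J}$ are then isomorphic through linear maps that preserve each summand. Apply $D_{\mathrm{cris}}$ at $v_0$. The Hodge filtrations lie in one orbit of the centralizer of $\varphi$ in $\prod_{j\in J}\operatorname{GL}(\mathfrak g_{v_0,j})$. An element of this centralizer is determined by one component in each cycle. So the orbit has dimension at most $h^2|J|/R$. Since $\dim\prod_{j\in J}\check D_{v_0,j}\ge\epsilon|J|$, we obtain (4.1).

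**The non-semisimple case.** The Zariski closure of $G_L$ in $\operatorname{Aut}(\mathfrak g_{x,j_0})$ has nontrivial unipotent radical. By the Borel–Tits theorem [BoT71], it normalizes a proper parabolic subalgebra. The Galois conjugates of this subalgebra form a $G_K$-stable family of proper parabolic subalgebras of the $\mathfrak g_{x,j}$. Let $\mathfrak u$ be the sum of their nilradicals.

At each $v\mid p$, the functor $D_{\mathrm{cris}}$ gives a $\varphi$-stable family of proper parabolics $\mathfrak p_{v,j}\subset\mathfrak g_{v,j}$, with nilradicals $\mathfrak u_{v,j}$. For a subspace $\mathfrak a\subseteq\mathfrak g_v$, put $\deg\mathfrak a=\sum_qq\dim\operatorname{gr}_F^q\mathfrak a$, where $F$ is the Hodge filtration at $x$. We claim that
$$\sum_{v\mid p}\sum_{j\in J}\deg\mathfrak u_{v,j}=0.\tag{4.2}$$
Indeed, the determinant of $\operatorname{Ind}_{G_K}^{G_{\mathbb Q}}\mathfrak u$ is a finitely ramified crystalline character of $G_{\mathbb Q}$. It is therefore a power of the cyclotomic character times a character of finite order. The exponent is, up to sign, the left side of (4.2). It vanishes because $\mathfrak u$ is pure of weight zero, by the Weil conjectures.

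Call a pair $(v,j)$ *special* if $\mathfrak p_{v,j}+F^0\mathfrak g_{v,j}\ne\mathfrak g_{v,j}$. We estimate the terms of (4.2).

- If $j$ is compact at $v$, the pair is not special and contributes $0$.
- A special pair contributes at most $nh$, since the Hodge degrees lie in $[-n,n]$.
- A noncompact pair that is not special contributes at most $-1$.

To prove the last estimate, choose a Cartan subalgebra in $\mathfrak p_{v,j}\cap F^0$, and a nonzero cocharacter $\mu$ of the corresponding torus that splits $F$. As the pair is not special, the negative of each root of $\mathfrak u_{v,j}$ occurs in $F^0$. So $\mu$ is nonpositive on every root of $\mathfrak u_{v,j}$. These roots span the dual of the Cartan subalgebra, because $\mathfrak g_{v,j}$ is simple and the parabolic is proper. Hence $\mu$ is negative on at least one of them.

Let $\nu$ be the number of special pairs. By (3) and (4.2),
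$$0\le nh\,\nu-(\epsilon|J|-\nu).$$
Thus some $v$ occurs in at least $\epsilon'|J|$ special pairs. After shrinking $\Sigma$, this place and the set of special indices are independent of $x$.

For a given parabolic $\mathfrak p_{v,j}$, the special filtrations form the complement of its open orbit in $\check D_{v,j}$. This is a proper closed subset. A $\varphi$-stable family of parabolics is determined by one member in each cycle, so such families depend on at most $h|J|/R$ parameters. The period image of $\Sigma$ therefore has codimension at least $\epsilon'|J|-h|J|/R$. This gives (4.1). ∎

## 5. Applications to Integral Points

We now combine the preceding sections.

- §5.1 proves the non-density theorem.
- §5.2 applies it to every subvariety of a Hilbert scheme.

### 5.1 Non-density

**Fact 5.1a** (Bogomolov [Bog80]). *For an abelian variety over a number field, the image of Galois on the $\ell$-adic Tate module contains an open subgroup of the homotheties $\mathbb Z_\ell^\times$.*

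**Theorem 5.1.** *Theorem 1.5 holds with "null" in place of "mobile".*

By Proposition 2.3, this implies Theorem 1.5.

*Proof.* Suppose that the integral points are Zariski dense. By the Chevalley–Weil theorem, this persists on any geometrically connected finite étale cover of $Y$, after enlarging $K$ and $S$. The hypotheses on $\xi$ persist as well.

**Step 1: a constant Albanese variety.** The polarized abelian scheme $\operatorname{Pic}^0_{Z/Y}$ spreads out over the model. By Faltings' finiteness theorem [Fal83], its fibres at integral points fall into finitely many isomorphism classes. It is therefore isotrivial, and becomes constant on a finite étale cover. Let $A$ be the dual of its fibre.

A zero-cycle of positive degree on the generic fibre of $Z\to Y$ defines a multiple of the Albanese map. This is a rational map $\alpha\colon Z\dashrightarrow A$, and it is a morphism because $Z$ is smooth. On each fibre it induces an isogeny from the Albanese variety.

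After a further cover, the group $G$ of §3.1 is connected. From now on we do not enlarge $K$.

**Step 2: the choice of level.** Let $h$ be as in (3.2). Put $\epsilon=1/(2h)$, and choose $R$ as in Theorem 4.4. Let $\widetilde K$ be the Galois closure of $K$ over $\mathbb Q$.

Apply Fact 5.1a to $\operatorname{Res}_{K/\mathbb Q}A$ over $\widetilde K$. It gives an odd integer $a\ge b_0$ such that some element of $G_{\widetilde K}$ acts on the $2$-adic Tate module as multiplication by $a$. Choose a power $m$ of $2$ for which Corollary 3.5 holds with the integers $a,a^2,\dots,a^R$.

**Step 3: connected monodromy.** We may assume that $Z_m\to Y$ has connected algebraic monodromy group, without changing $K$. To see this, take a lattice in its middle $2$-adic cohomology and reduce it modulo $4$. By Hermite's theorem, the resulting $G_K$-modules at integral points fall into finitely many isomorphism classes. Choose a class that occurs on a Zariski dense set.

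The isomorphisms with this constant module form a finite étale cover with dense integral points. A component with dense integral points is geometrically connected. On it, the geometric monodromy is trivial modulo $4$, and so has connected Zariski closure. The ideals $\mathfrak g_i$, their gradings and the sets $\Xi_i$ are unchanged.

**Step 4: the choice of prime.** By Chebotarev's theorem, there are arbitrarily large primes $p$ that split completely in $\widetilde K$ and whose Frobenius acts as multiplication by $a$ on $(\operatorname{Res}_{K/\mathbb Q}A)[m]$. For such $p$, every $\operatorname{Frob}_v$ with $v\mid p$ acts as $a$ on $A[m]$. Apply §4.1 to $Z_m\to Y$ and this prime.

Fix an isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$, and let $v_0$ be the place determined by $K\subset\mathbb C$. The de Rham ideals at $v_0$ are then those of §3.3. The comparison isomorphism commutes with the deck transformations of $Z_m\to Z$. So $\Xi_i$ is also the set of characters of $A[m](\overline K)$ on whose étale eigenspace the ideal indexed by $i$ acts nontrivially. In particular,
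$$\Xi_{\sigma i}=\sigma\,\Xi_i\qquad(\sigma\in G_K).$$

**Step 5: the choice of orbit.** Call $i$ *long* if, for $1\le j\le R$, the set $\Xi_i$ is not stable under $\chi\mapsto\chi^{a^j}$. Galois commutes with homotheties, so both this property and $|\Xi_i|$ are constant on $G_K$-orbits. By Step 4, a long index lies in a cycle of length greater than $R$ for every $\operatorname{Frob}_v$.

Corollary 3.5 and (3.2) give
$$\sum_{\substack{i\text{ long}\\ \text{noncompact at }v_0}}|\Xi_i|\ \ge\ \frac{m^{2g}}2\ \ge\ \epsilon\sum_{i\in I}|\Xi_i|.$$
Hence some orbit $J$ of long indices has at least $\epsilon|J|$ elements that are noncompact at $v_0$. This contradicts Theorem 4.4. ∎

### 5.2 Finiteness

*Proof of Theorems 1.2 and 1.4.* Choose $d_0$ large enough for §§2.2–2.3. Suppose that infinitely many members of $\mathscr H$, with pairwise non-isomorphic geometric generic fibres, are of the stated form. They are integral points of the open subscheme of the Hilbert scheme that parametrizes smooth subschemes. This subscheme is of finite type.

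Let $Y_0$ be a positive-dimensional irreducible component of their Zariski closure in the generic fibre. It has dense $K$-points, so it is geometrically irreducible. Choose a projective resolution $Y\to Y_0$. After enlarging $S$, it extends to a proper morphism of models. The given points in the locus where it is an isomorphism lift to a Zariski dense set $\Sigma$ of integral points of $Y$.

Let $Z\to Y$ be the universal family. Its fibres are connected and irregular, by the Lefschetz theorem. Its Kodaira–Spencer map is nonzero on a dense open subset, since otherwise the general fibres would be isomorphic.

In the situation of Theorem 1.4, choose $y\in\Sigma$ in this open subset, and a nonzero Kodaira–Spencer class $\xi$ at $y$. It is null by Proposition 2.5(2).

In the situation of Theorem 1.2, consider the triples consisting of a point $y\in Y$, divisors $D_1,\dots,D_c$ defining a complete intersection $X\subset M$ of the given type, and an isomorphism $Z_y\simeq X$. Since $\omega_X$ is ample, these triples form a scheme of finite type. It dominates $Y$, because its image contains $\Sigma$. By generic smoothness, at a general $y$ every Kodaira–Spencer class comes from a first-order deformation of the $D_i$. Choose a nonzero one, $\xi$. It is null by Propositions 2.5(1) and 2.3.

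In both cases, Lemma 2.4 shows that $\xi$ acts nontrivially on $E^n(P)$ for every $P$. Theorem 5.1 now contradicts the density of $\Sigma$. ∎

*Proof of Corollary 1.3.* A projective embedding of $\mathcal M$ places the closures in question in a set $\mathscr H$ as in Convention 1.1. By Theorem 1.2, they fall into finitely many isomorphism classes over $\overline K$.

The complete intersections in a given class form a constructible subset of the Hilbert scheme of $M$. On a smooth irreducible locally closed piece of this subset, the Kodaira–Spencer map vanishes. Its tangent vectors therefore come from $H^0(X,T_M|_X)$, which equals $H^0(M,T_M)$ by Lemma 2.4. So the piece is everywhere tangent to the orbits of $\operatorname{Aut}^0(M)$, and a dense open subset of it lies in one orbit. Noetherian induction gives finitely many orbits. If $H^0(M,T_M)=0$, the orbits are points. ∎

## References

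- **[And92]** Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).
- **[BT19]** B. Bakker and J. Tsimerman, *The Ax–Schanuel conjecture for variations of Hodge structures*, Invent. Math. 217 (2019).
- **[Bog80]** F. Bogomolov, *Sur l'algébricité des représentations $\ell$-adiques*, C. R. Acad. Sci. Paris 290 (1980).
- **[BoT71]** A. Borel and J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971).
- **[CZ24]** D. Corwin and S. Zehavi, *The unipotent Chabauty–Kim–Kantor method for relative completions*, arXiv preprint, 2024.
- **[Del71]** P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- **[Del87]** P. Deligne, *Un théorème de finitude pour la monodromie*, in Discrete Groups in Geometry and Analysis, Birkhäuser, 1987.
- **[Fal83]** G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).
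- **[Gre85]** M. Green, *The period map for hypersurface sections of high degree of an arbitrary variety*, Compositio Math. 55 (1985).
- **[JKLM22]** A. Javanpeykar, T. Krämer, C. Lehn and M. Maculan, *The monodromy of families of subvarieties on abelian varieties*, arXiv:2210.05166.
- **[JL17]** A. Javanpeykar and D. Loughran, *Complete intersections: moduli, Torelli, and good reduction*, Math. Ann. 368 (2017).
- **[Kan20]** N. Kantor, *Rank-favorable bounds for rational points on superelliptic curves of small rank* is not used here; the reference is to N. Kantor's Oxford doctoral thesis on relative completions and the Chabauty–Kim method, as cited in [CZ24].
- **[KM23]** T. Krämer and M. Maculan, *Arithmetic finiteness of very irregular varieties*, arXiv:2310.08485.
- **[KM25]** T. Krämer and M. Maculan, *The Shafarevich conjecture for varieties with globally generated cotangent*, arXiv:2503.20570.
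- **[LS20]** B. Lawrence and W. Sawin, *The Shafarevich conjecture for hypersurfaces in abelian varieties*, arXiv:2004.09046.
- **[LV20]** B. Lawrence and A. Venkatesh, *Diophantine problems and $p$-adic period mappings*, Invent. Math. 221 (2020).
- **[LWP77]** D. Lieberman, R. Wilsker and C. Peters, *A theorem of local-Torelli type*, Math. Ann. 231 (1977).
- **[Muk81]** S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).
- **[Pet90]** C. Peters, *Rigidity for variations of Hodge structure and Arakelov-type finiteness theorems*, Compositio Math. 75 (1990).
- **[Zeh26]** S. Zehavi, *The Chabauty–Kim dimension inequality via noncommutative Iwasawa theory*, arXiv:2611.18218.
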